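\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\Cone}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[The Sharp Angle for Uniqueness of Self-shrinkers]{The Sharp Angle for Uniqueness of Self-shrinkers Asymptotic to a Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a self-shrinker of any dimension and codimension is determined by its asymptotic cone over a single metric ball of radius greater than $\pi/4$ in the link. No asymptotics are assumed outside this sector, so the cone may have arbitrary singularities there. The constant $\pi/4$ is optimal in every dimension, and for surfaces the condition is necessary as well as sufficient. As applications, we obtain uniqueness and splitting theorems for self-shrinkers with singular asymptotic cones.
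\end{abstract}

\maketitle

\section{Introduction}

An $n$-dimensional submanifold $\Sigma$ of $\R^N$, with position vector $X$ and mean curvature vector $\mathbf H$, is a self-shrinker if
\begin{equation}\label{ShrinkerEqn}
\mathbf H+\tfrac12X^\perp=0.
\end{equation}
Equivalently, $\sqrt{-t}\,\Sigma$ moves by mean curvature. Such flows describe singularities, by Huisken's monotonicity formula \cite{H}. L.~Wang \cite{W} proved that a connected, properly embedded self-shrinking end in $\R^{n+1}$ is determined by its asymptotic cone, provided that the link of the cone is smooth and closed. In this paper we determine how large a part of the cone is needed for this conclusion.

Throughout, $N>n\ge2$, $\Gamma$ is a connected $(n-1)$-manifold without boundary, and $\gamma:\Gamma\to S^{N-1}$ is a smooth immersion with normal bundle $E$ in $S^{N-1}$. The induced metric on $\Gamma$ may be incomplete. For $p\in\Gamma$, the intrinsic distance from $p$ to the edge of $\Gamma$ is
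\[
\delta(p)=\sup\{\rho>0:\text{ the closed metric ball }\bar B_\rho(p)\subset\Gamma\text{ is compact}\}.
\]
In particular, $\delta\equiv\infty$ if $\Gamma$ is closed. A \emph{neighborhood of infinity} is an open subset of $\R\times\Gamma$ which contains a set $[\sigma_K,\infty)\times K$ for every compact $K\subset\Gamma$. A \emph{shrinking sheet over $\Gamma$} is a self-shrinking immersion
\begin{equation}\label{GraphEqn}
X(\sigma,\theta)=e^\sigma\big(\gamma(\theta)+u(\sigma,\theta)\big),\qquad u(\sigma,\theta)\in E_\theta,
\end{equation}
of a neighborhood of infinity, such that $u$ and all its derivatives tend to zero as $\sigma\to\infty$, locally uniformly on $\Gamma$. This is the usual locally smooth convergence of blow-downs, imposed only along the cone over $\gamma$. We identify two sheets if they agree on a neighborhood of infinity. Our main result is:

\begin{thm}\label{UniqueThm}
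If $\delta(p)>\pi/4$ for some $p\in\Gamma$, then there is at most one shrinking sheet over $\Gamma$. Consequently, two connected $n$-dimensional self-shrinkers which are properly embedded in the same open subset of $\R^N$, and each of which contains a sheet over such a $\Gamma$, coincide.
\end{thm}

There is no condition on the curvature, the topology or the injectivity radius of $\Gamma$. The constant cannot be lowered, and the inequality must be strict:

\begin{thm}\label{SharpThm}
\begin{itemize}
\item[(a)] Let $n=2$ and let $\Gamma$ be an open arc of length at most $\pi/2$. If there is one shrinking sheet over $\Gamma$, then there are uncountably many.
\item[(b)] For all $N>n\ge2$ there is a nonplanar shrinking sheet over the totally geodesic link $\Gamma=\{x\in S^{n-1}:|x_2|<x_1\}$, on which $\max\delta=\pi/4$.
\end{itemize}
\end{thm}

Thus a two-dimensional shrinking sheet is determined by its cone if and only if its link is closed or has length greater than $\pi/2$.

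Wang's proof adapts the Carleman estimates of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. Bernstein \cite{B} found an elliptic proof, and Khan \cite{K} extended the theorem to immersed closed links in any codimension. For flows that are not self-similar, Daniels-Holgate and Hershkovits \cite{DH} proved backward uniqueness at isolated conical singularities. The closest result to ours is the recent theorem of Liu \cite{Liu}, which gives uniqueness for the singular cones $\Cone_0\times\R^k$, where $\Cone_0$ has a smooth closed link. In our notation, the links in \cite{W,B,K} have $\delta\equiv\infty$, and the regular parts of those in \cite{Liu} have points with $\delta\ge\pi/2$. Since $\delta$ is unchanged under Riemannian coverings, Theorem \ref{UniqueThm} also applies to convergence with multiplicity, as considered in \cite{K}.

The angle in Theorem \ref{UniqueThm} has a counterpart in the linear theory. For bounded solutions of $|\partial_tf-\Delta f|\le C(|f|+|\nabla f|)$ in a circular cone in $\R^n$, an example of Escauriaza (see \cite{LS}) shows that backward uniqueness fails if the opening angle is less than $90^\circ$. Li and \v Sver\'ak \cite{LS} conjectured that $90^\circ$ is critical; they also report that this had been announced, without published proof, for the heat equation itself. Carleman estimates give backward uniqueness above about $109.5^\circ$ \cite{LS}, above $99^\circ$ \cite{WW}, and above about $95^\circ$ in the plane \cite{R}. Liu's argument is based on an estimate of this type. Theorem \ref{UniqueThm} reaches the opening angle $90^\circ$, and does so on curved cones. It relies on self-similarity and does not settle the conjecture of \cite{LS}.

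Our proof uses no Carleman estimate. We replace $\sigma$ by a complex variable $s=\sigma+i\alpha$. The main part of the equation for $u$ is
\[
u_{ss}+\Delta_\Gamma u-\tfrac12e^{2s}u_s .
\]
In the variables $(\alpha,\theta)$ this is a wave operator with speed one, and for $0\le\alpha\le\pi/2$ its large last term is a damping term. We deduce that every sheet extends holomorphically in $s$ to $|\alpha|<\min\{\delta(\theta),\pi/2\}$ for large $\sigma$, and remains small there (Proposition \ref{ExtProp}). The main difficulty is that the complexified quasilinear equation is not hyperbolic, so the energy estimate loses a derivative. The lost derivative has a coefficient of size $e^{-2\sigma}$, and an elliptic estimate on the deformed contour recovers it at the matching cost $e^{2\sigma}$. Finally, on a line $|\alpha|=\alpha_1>\pi/4$ the real part of $e^{2s}$ is negative, as for self-expanders. There the difference of two sheets has Gaussian decay by an elementary estimate, and the Phragm\'en--Lindel\"of principle forces it to vanish.

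Several ingredients are borrowed from other settings. The continuation of solutions of elliptic equations by means of hyperbolic ones goes back to Lewy \cite{Le}. Complex dilations come from spectral theory \cite{BC}, where Simon \cite{S} combined them with a Phragm\'en--Lindel\"of argument to exclude positive eigenvalues. Lemma \ref{ClosedLem} uses the parameter trick for analyticity (see \cite{An}), and Lemma \ref{DecayLem} uses Aronson's weight \cite{Ar}. The examples in Theorem \ref{SharpThm} are nonlinear analogues of Escauriaza's, and we construct them by Nagumo's method for the Cauchy--Kovalevskaya theorem (see \cite{Wa}).

We now give applications to singular cones. Let $S\subset\Cone\subset\R^N$ be closed cones with $0\in S$, such that $\Cone\setminus S$ is a smooth embedded $n$-manifold. We call $(\Cone,S)$ \emph{wide} if some ray of $\Cone$ makes an angle greater than $\pi/4$ with every ray of $S$. We say that $\Sigma$ is \emph{asymptotic to $\Cone$ away from $S$} if $\lambda\Sigma\to\Cone$ locally smoothly in $\R^N\setminus S$, with multiplicity one, as $\lambda\to0+$. Nothing is required of the structure of $S$, or of $\Sigma$ near $S$.

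\begin{cor}\label{ConeCor}
Let $(\Cone,S)$ be wide, and let $W\subset\R^N$ be open with bounded complement. Then at most one connected self-shrinker properly embedded in $W$ is asymptotic to $\Cone$ away from $S$.
\end{cor}

Wang's theorem is the case $S=\{0\}$. Liu's is the case $\Cone=\Cone_0\times\R^k$ and $S=\{0\}\times\R^k$.

\begin{cor}\label{RigidCor}
Let $\Sigma$ be a connected self-shrinker properly embedded in $\R^N$.
\begin{itemize}
\item[(a)] If $\Sigma$ contains a sheet over a minimal immersion $\gamma$, and $\delta>\pi/4$ somewhere on $\Gamma$, then $\Sigma$ is an $n$-plane. This applies in particular to a flat circular sector with opening angle greater than $90^\circ$.
\item[(b)] If $(\Cone_0\times\R^k,S_0\times\R^k)$ is wide and $\Sigma$ is asymptotic to $\Cone_0\times\R^k$ away from $S_0\times\R^k$, then $\Sigma=\Sigma_0\times\R^k$ for some self-shrinker $\Sigma_0$.
\end{itemize}
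\end{cor}

Part (a) is due to Khan \cite{K} for closed links. Part (b) is proved in \cite{Liu} when $S_0=\{0\}$ and a complete self-shrinker asymptotic to $\Cone_0$ is given. The examples in Theorem \ref{SharpThm} are incomplete, and we do not know whether wideness can be dropped from Corollary \ref{ConeCor}.

\section{Notation and Auxiliary Lemmas}

In this section we derive the equation for a sheet, construct approximate solutions that are holomorphic in the radial variable, and choose the contours for the continuation.

We give $\R\times\Gamma$ the product metric $\bar g$. The symbols $\nabla$, $\dv$ and $\Delta$ refer to $\Gamma$ and the normal connection of $E$, and $D=(\partial_\sigma,\nabla)$. The indices $\mu,\nu$ run from $0$ to $n-1$, with $0$ standing for $\sigma$. We write
\[
s=\sigma+i\alpha,\qquad w=e^{2s}.
\]
A section of $E\otimes\Cx$ over an open subset of $\Cx\times\Gamma$ is called \emph{holomorphic} if it is smooth, and holomorphic in $s$. For such sections $D=(\partial_s,\nabla)$. Holomorphic extensions are always taken along vertical segments that start at real values of $s$, so they are unique. The bracket $\la\,,\ra$ is the Hermitian product, linear in its first entry, and a dot is the bilinear product. Positive constants $C$ and $c$ may change from line to line.

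\begin{lem}\label{EqnLem}
Let $K\subset\Gamma$ be compact. If $|u|+|Du|$ is sufficiently small, then over $K$ the map \eqref{GraphEqn} is a self-shrinking immersion if and only if
\begin{equation}\label{MainEqn}
\M[u]:=G^{\mu\nu}(\theta,u,Du)D_\mu D_\nu u+F(\theta,u,Du)=\tfrac12wu_s
\end{equation}
for real $s$. The scalar coefficients $G^{\mu\nu}$ and the section $F$ are smooth in $\theta$, holomorphic in $(u,Du)$ near zero, and real for real arguments. Moreover $G^{\mu\nu}(\theta,0,0)=\bar g^{\mu\nu}$.
\end{lem}

\begin{proof}
The vectors $T_\mu=e^{-\sigma}\partial_\mu X$ are affine functions of $(u,Du)$ whose coefficients depend only on $\theta$. Let $(G^{\mu\nu})$ be the inverse of $(T_\mu\cdot T_\nu)$, and let $\Pi$ be the projection onto $E_\theta$ whose kernel is spanned by the $T_\mu$. Both are rational in $(u,Du)$ and regular at zero, where $T_\mu\cdot T_\nu=\bar g_{\mu\nu}$. If $X_{\mu\nu}$ denotes the $\bar g$-Hessian of $X$, then \eqref{ShrinkerEqn} says that
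\[
\Pi\big(e^{-2\sigma}G^{\mu\nu}X_{\mu\nu}+\tfrac12X\big)=0.
\]
The difference $e^{-\sigma}X_{\mu\nu}-D_\mu D_\nu u$ is affine in $(u,Du)$, and $\Pi$ fixes $D_\mu D_\nu u$. Since $T_0=\gamma+u+u_\sigma$ lies in the kernel of $\Pi$, we have $\Pi X=-e^\sigma u_\sigma$. This gives \eqref{MainEqn}.
\end{proof}

Next we record the form of unique continuation that we need.

\begin{lem}\label{ContLem}
Two small real solutions of \eqref{MainEqn} on a connected open subset of $\R\times\Gamma$ coincide if they agree to infinite order at a point. Two connected $n$-dimensional self-shrinkers, properly embedded in the same open set, coincide if they share a nonempty open subset.
\end{lem}

\begin{proof}
Written as a graph over a tangent plane, a self-shrinker solves an analytic elliptic system. Smooth solutions of such systems are analytic \cite{M}. Hence, in both situations, the set of points of contact of infinite order is open as well as closed.
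\end{proof}

From now until the end of Section \ref{UniqueSec}, $u$ is a shrinking sheet over $\Gamma$.

\begin{lem}\label{ApproxLem}
For each $m\ge1$ there is a section $u_m=\sum_{j=1}^me^{-2js}\phi_j(\theta)$, with the $\phi_j$ smooth and real, such that the following holds over each compact subset of $\Gamma$ when $\sigma$ is large:
\begin{align}
|D^j(u-u_m)|&\le C_je^{-2(m+1)\sigma}&&\text{for real $s$ and all }j\ge0,\label{ApproxEqn1}\\
\big|\M[u_m]-\tfrac12w\partial_su_m\big|&\le Ce^{-2m\sigma}&&\text{for complex }s.\label{ApproxEqn2}
\end{align}
\end{lem}

\begin{proof}
In the variable $t=e^{-2\sigma}$ we have $\partial_\sigma=-2t\partial_t$, and \eqref{MainEqn} reads $u_t=-\M[u]$. We claim that $D^j\partial_t^ku$ is bounded for all $j,k$. This is true for $k=0$. Because $\partial_t\partial_\sigma=(\partial_\sigma-2)\partial_t$, the section $\partial_t^{k+1}u=-\partial_t^k\M[u]$ is a smooth function of $\theta$ and the $D^j\partial_t^lu$ with $j\le2$, $l\le k$. The claim follows by induction.

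Therefore $u$ is smooth in $(t,\theta)$ up to $t=0$, where it vanishes. Let $u_m$ be its Taylor polynomial of degree $m$ in $t$. Then \eqref{ApproxEqn1} holds, and $\M[u_m]+\partial_tu_m=O(t^m)$ for $t>0$. The last expression is holomorphic and uniformly bounded for $t$ in a fixed disk about $0$, so the Schwarz lemma gives \eqref{ApproxEqn2}.
\end{proof}

We will restrict holomorphic sections to contours $s=\zeta(\sigma,\theta)$, where $\zeta$ is smooth and $\zeta_\sigma\ne0$. If $f$ is holomorphic and $U(\sigma,\theta)=f(\zeta(\sigma,\theta),\theta)$, then by the chain rule the restriction of $Df$ is
\begin{equation}\label{ChainEqn}
D^\zeta U:=\big(\zeta_\sigma^{-1}U_\sigma,\ \nabla U-\zeta_\sigma^{-1}\nabla\zeta\otimes U_\sigma\big).
\end{equation}
Likewise, the restriction of $D^2f$ is $D^\zeta D^\zeta U$. We call a second order operator with scalar principal part $A^{\mu\nu}D_\mu D_\nu$ \emph{strongly elliptic} if $\Re A^{\mu\nu}\xi_\mu\xi_\nu\ge c|\xi|^2$ for real $\xi$. Such operators satisfy the usual interior $H^2$ and Schauder estimates, and the Schauder estimate for the Dirichlet problem \cite{ADN}.

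\begin{lem}\label{ContourLem}
Let $0<\alpha_0<\min\{\delta(p),\pi/2\}$. There is $h\in C_c^\infty(\R\times\Gamma)$ with
\[
0\le h<\pi/2,\qquad h(0,p)>\alpha_0,\qquad\sup|\nabla h|<1,
\]
such that the operators $P_\tau=\bar g^{\mu\nu}D^{\zeta_\tau}_\mu D^{\zeta_\tau}_\nu$, where $\zeta_\tau=\sigma+i\tau h$, are strongly elliptic uniformly in $\tau\in[0,1]$.
\end{lem}

\begin{proof}
Choose $\rho<\min\{\delta(p),\pi/2\}$ and $0<q<1$ with $q\rho>\alpha_0$. The function $q\max\{\rho-\operatorname{dist}(p,\cdot),0\}$ is $q$-Lipschitz and has compact support. Mollifying it in finitely many small charts, we obtain $h_0\in C_c^\infty(\Gamma)$ with $0\le h_0<\pi/2$, $h_0(p)>\alpha_0$ and $\sup|\nabla h_0|<1$. Put $h=\chi(\sigma/L)h_0(\theta)$, where $\chi\in C_c^\infty(\R)$, $0\le\chi\le1$ and $\chi(0)=1$. Since $h_\sigma=O(1/L)$, the real part of the principal symbol of $P_\tau$ at $\xi=(\xi_0,\xi')$ is
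\[
(1-\tau^2|\nabla h|^2)\xi_0^2+|\xi'|^2+O(1/L)|\xi|^2 .
\]
It suffices to take $L$ large.
\end{proof}

\section{Proof of Theorem \ref{UniqueThm}}\label{UniqueSec}

We first continue a single sheet to complex $s$. Fix $p$, $\alpha_0$ and $h$ as in Lemma \ref{ContourLem}, and a smooth compact domain $Q\subset\R\times\Gamma$ whose interior contains $\supp h$. Set
\[
m=2(n+7),\qquad v=u-u_m .
\]
Now translate $h$ and $Q$ by a large number $\sigma_1$ in the $\sigma$ direction, keeping their names, and put $\Lambda=e^{2\sigma_1}$. Over $Q$, $|w|$ is comparable to $\Lambda$. Unless stated otherwise, constants are independent of $\sigma_1$ and $\tau$. For $\tau\in[0,1]$, let
\[
\Omega_\tau=\{(\sigma+i\alpha,\theta):(\sigma,\theta)\in Q,\ 0\le\alpha\le\tau h(\sigma,\theta)\}.
\]
If $f$ is defined on $\Omega_\tau$, we write $f^\tau(\sigma,\theta)=f(\zeta_\tau(\sigma,\theta),\theta)$, and we take norms of $f^\tau$ over $Q$. For holomorphic $f$, \eqref{ChainEqn} shows that $\sum_{j\le l}|(D^jf)^\tau|$ and $\sum_{j\le l}|D^j(f^\tau)|$ are comparable for each $l$.

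We call $\tau$ \emph{admissible} if $u$ extends holomorphically to a neighborhood of $\Omega_\tau$ and
\begin{equation}\label{BootEqn}
\|v^{\tau'}\|_{C^3}\le\Lambda^{-1}\qquad\text{for all }0\le\tau'\le\tau .
\end{equation}
In this case
\begin{equation}\label{SmallEqn}
|D^ju|\le C\Lambda^{-1}\quad\text{on }\Omega_\tau,\qquad0\le j\le3,
\end{equation}
and, by the identity theorem, \eqref{MainEqn} holds near $\Omega_\tau$. The key estimate is the following improvement of \eqref{BootEqn}.

\begin{lem}\label{AprioriLem}
If $\sigma_1$ is sufficiently large, then $\|v^\tau\|_{C^3}\le C\Lambda^{-2}$ for every admissible $\tau$.
\end{lem}

\begin{proof}
Put $f=v_{ss}+\Delta v-\frac12wv_s$. By \eqref{SmallEqn}, $|G^{\mu\nu}(\theta,u,Du)-\bar g^{\mu\nu}|\le C\Lambda^{-1}$. Comparing \eqref{MainEqn} with \eqref{ApproxEqn2}, we find that on $\Omega_\tau$
\begin{equation}\label{ErrorEqn}
|f|\le C\big(\Lambda^{-1}|D^2v|+|Dv|+|v|+\Lambda^{-m}\big).
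\end{equation}

First, we remove the second derivatives from this bound. On $Q$ we have $P_\tau v^\tau=(f+\frac12wv_s)^\tau$. We use the interior $H^2$ estimate near $\supp h$. On $Q\setminus\supp h$ the contour is real, and we use \eqref{ApproxEqn1}. Together these give
\[
\|v^\tau\|_{H^2}\le C\big(\Lambda^{-1}\|v^\tau\|_{H^2}+\Lambda\|v^\tau\|_{H^1}+\Lambda^{-m}\big).
\]
For large $\Lambda$ the first term on the right is absorbed. Then \eqref{ErrorEqn} yields
\begin{equation}\label{NoLossEqn}
\|f^\tau\|_{L^2}\le C\big(\|v^\tau\|_{H^1}+\Lambda^{-m}\big).
\end{equation}

Next, we make an energy estimate in $\alpha$. Since $v_\alpha=iv_s$, the definition of $f$ reads
\[
v_{\alpha\alpha}-\Delta v=\tfrac i2wv_\alpha-f .
\]
Let $\mathsf e=|v_\alpha|^2+|\nabla v|^2+|v|^2$ and $J=2\Re\la\nabla v,v_\alpha\ra$, so that $J$ is tangent to $\Gamma$ and $|J|\le\mathsf e$. On $\Omega_\tau$ we have $0\le\alpha<\pi/2$, and so $\Re(iw)=-e^{2\sigma}\sin2\alpha\le0$. Hence
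\begin{equation}\label{EnergyEqn}
\partial_\alpha\mathsf e-\dv J=\Re(iw)|v_\alpha|^2+2\Re\la v-f,v_\alpha\ra\le2\mathsf e+|f|^2 .
\end{equation}
Define
\[
\mathcal E(\tau)=\int_Q\big(\mathsf e^\tau+\tau\nabla h\cdot J^\tau\big).
\]
As $\sup|\nabla h|<1$, this is comparable to $\|v^\tau\|_{H^1}^2$. By the chain rule,
\[
\partial_\tau\big(\mathsf e^\tau+\tau\nabla h\cdot J^\tau\big)=h\,(\partial_\alpha\mathsf e-\dv J)^\tau+\dv(hJ^\tau).
\]
The last term has integral zero, since $h$ is supported in the interior of $Q$. Thus \eqref{EnergyEqn} and \eqref{NoLossEqn} give $\mathcal E'\le C\mathcal E+C\Lambda^{-2m}$ on the interval of admissible values. By \eqref{ApproxEqn1}, $\mathcal E(0)\le C\Lambda^{-2m}$. Gronwall's inequality now implies
\begin{equation}\label{L2Eqn}
\|v^\tau\|_{H^1}\le C\Lambda^{-m}.
\end{equation}

Finally, we pass to the $C^3$ norm. With $\zeta=\zeta_\tau$, the section $U=u^\tau$ solves
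\begin{equation}\label{SliceEqn}
G^{\mu\nu}(\theta,U,D^\zeta U)D^\zeta_\mu D^\zeta_\nu U=\tfrac12e^{2\zeta}D^\zeta_0U-F(\theta,U,D^\zeta U).
\end{equation}
We have $\|U\|_{C^3}\le C\Lambda^{-1}$. Hence the operator on the left is close to $P_\tau$, so it is uniformly strongly elliptic, and both its coefficients and the right side are bounded in $C^2$. The interior Schauder estimate near $\supp h$, and \eqref{ApproxEqn1} elsewhere, give $\|v^\tau\|_{C^{3,1/2}}\le C$. By the Gagliardo--Nirenberg inequality and \eqref{L2Eqn},
\[
\|v^\tau\|_{C^3}\le C\|v^\tau\|_{L^2}^{\frac1{n+7}}\|v^\tau\|_{C^{3,1/2}}^{\frac{n+6}{n+7}}\le C\Lambda^{-\frac m{n+7}}=C\Lambda^{-2}.\qedhere
\]
\end{proof}

The next lemma shows that the continuation cannot stop while \eqref{BootEqn} holds.

\begin{lem}\label{ClosedLem}
If $\sigma_1$ is sufficiently large, then the set of admissible $\tau$ contains $0$ and is closed.
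\end{lem}

\begin{proof}
In this proof $\sigma_1$ is fixed, and constants may depend on it. Suppose either that $\tau=0$ and $x_0\in Q$, or that $\tau$ is admissible and $x_0\in\supp h$. Put $\zeta=\zeta_\tau$ and $U=u^\tau$. Let $B\subset\R\times\Gamma$ be a small ball about $x_0$, and let $\eta\in C_c^\infty(B)$ be real and equal to $1$ on the concentric ball $B'$ of half the radius.

Let $\Phi(z,Z)$ be the difference of the two sides of \eqref{SliceEqn}, with $\zeta+z\eta$ in place of $\zeta$ and $U+Z$ in place of $U$. Here $z\in\Cx$, and $Z\in C^{2,1/2}(\bar B)$ vanishes on $\partial B$. On a neighborhood of $(0,0)$, $\Phi$ is a bounded holomorphic map into $C^{0,1/2}(\bar B)$, and $\Phi(0,0)=0$. The derivative $\partial_Z\Phi(0,0)$ is a strongly elliptic operator whose coefficients are bounded in $C^1$, by \eqref{BootEqn}. If the radius of $B$ is small, the Poincar\'e inequality shows that the negative of this operator is coercive on $H_0^1(B)$. By the Schauder estimate and the method of continuity, it is therefore an isomorphism between the H\"older spaces above. The radius, the neighborhood and all the bounds can be chosen independently of $\tau$ and $x_0$.

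The implicit function theorem gives $\eps>0$, independent of $\tau$ and $x_0$, and a holomorphic family $Z_z$, $|z|<\eps$, such that $Z_z$ is the only small solution of $\Phi(z,Z)=0$. By interior regularity, $Z_z(x)$ is smooth in $(z,x)$ for $x=(\sigma,\theta)\in B$. For small real $z$, the section $x\mapsto u(\zeta(x)+z\eta(x),\theta)$ solves the same Dirichlet problem as $U+Z_z$, and it tends to $U$ as $z\to0$. So the two are equal for small real $z$. Consequently, for $x\in B'$, the function
\[
\hat U(x,z)=U(x)+Z_z(x)
\]
continues $z\mapsto u(\zeta(x)+z,\theta)$ to the disk $|z|<\eps$.

The identity $\hat U_\sigma=\zeta_\sigma\hat U_z$ holds on $B'$ for small real $z$, hence for all $|z|<\eps$. It says that the formula $u(\zeta(x)+iy,\theta)=\hat U(x,iy)$, $|y|<\eps$, defines a holomorphic extension of $u$. These extensions agree where they overlap, by uniqueness of continuation along vertical segments.

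For $\tau=0$, together with \eqref{ApproxEqn1}, this shows that $0$ is admissible. If $\tau_*$ is the supremum of the admissible values, choose an admissible $\tau$ with $(\tau_*-\tau)\max h<\eps$. Then $u$ extends to a neighborhood of $\Omega_{\tau_*}$, and \eqref{BootEqn} holds up to $\tau_*$ by continuity.
\end{proof}

Combining the two lemmas, we obtain the extension result.

\begin{prop}\label{ExtProp}
Let $u$ be a shrinking sheet over $\Gamma$, let $p\in\Gamma$, and let $0<\alpha_0<\min\{\delta(p),\pi/2\}$. There are a neighborhood $V$ of $p$ and a number $\sigma_0$ such that $u$ extends to a holomorphic solution of \eqref{MainEqn} on $\{\sigma>\sigma_0,\ |\alpha|<\alpha_0\}\times V$, with
\begin{equation}\label{ExtEqn}
|D^ju|\le Ce^{-2\sigma},\qquad0\le j\le3 .
\end{equation}
\end{prop}

\begin{proof}
Let $\sigma_1$ be large. Since $\Omega_\tau$ is compact, Lemma \ref{AprioriLem} shows that the admissible values form an open subset of $[0,1]$. By Lemma \ref{ClosedLem}, $\tau=1$ is admissible. The set $V=\{\theta:h(\sigma_1,\theta)>\alpha_0\}$ does not depend on $\sigma_1$, and $\Omega_1$ contains $(\sigma_1+i\alpha,\theta)$ for $\theta\in V$ and $0\le\alpha\le\alpha_0$. At these points \eqref{SmallEqn} is \eqref{ExtEqn}. Letting $\sigma_1$ vary gives the extension for $\alpha\ge0$. For $\alpha\le0$, use $u(\bar s,\theta)=\overline{u(s,\theta)}$.
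\end{proof}

We now compare two sheets $u$ and $\tilde u$. Assume that $\delta(p)>\pi/4$, and fix
\[
\pi/4<\alpha_1<\alpha_0<\min\{\delta(p),\pi/2\}.
\]
We apply Proposition \ref{ExtProp} to both sheets, with a common precompact $V$. For the rest of this section, $v=u-\tilde u$.

\begin{lem}\label{DecayLem}
There are $\kappa>0$, $\sigma_2>\max\{\sigma_0,0\}$ and a neighborhood $V'\subset V$ of $p$ such that
\[
\int_{\sigma_2}^\infty\!\!\int_{V'}e^{2\sigma}\exp(2\kappa e^{2\sigma})\,|v(\sigma\pm i\alpha_1,\theta)|^2\,d\theta\,d\sigma<\infty .
\]
\end{lem}

\begin{proof}
By symmetry it is enough to work on $\alpha=\alpha_1$, where we regard $v$ as a function of $(\sigma,\theta)$. Let $A^{\mu\nu}=e^{-2i\alpha_1}G^{\mu\nu}(\theta,u,Du)$. Subtract the equations for $u$ and $\tilde u$, and multiply by $e^{-2i\alpha_1}$. In view of \eqref{ExtEqn}, this gives
\begin{equation}\label{DiffEqn}
\big|D_\mu(A^{\mu\nu}D_\nu v)-\tfrac12e^{2\sigma}v_\sigma\big|\le C(|v|+|Dv|).
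\end{equation}
Since $\cos2\alpha_1<0$ and $G^{\mu\nu}\to\bar g^{\mu\nu}$, for large $\sigma$ we have
\begin{equation}\label{SignEqn}
-\Re\big(A^{\mu\nu}\la D_\nu v,D_\mu v\ra\big)\ge c|Dv|^2 .
\end{equation}

Choose a real $\psi\in C_c^\infty(V)$ equal to $1$ on a neighborhood $V'$ of $p$. Let $\eta=\eta_1(\sigma)\eta_2(\theta)\ge0$, where $\eta_2\in C_c^\infty(V)$ equals $1$ near $\supp\psi$, and $\eta_1$ is nondecreasing, vanishes for $\sigma\le\sigma_2-1$, and equals $1$ for $\sigma\ge\sigma_2$. For $\eps>0$, put
\[
\varphi=\frac{\kappa\psi^2}{e^{-2\sigma}+\eps},\qquad\Psi=\eta^2e^{2\varphi}.
\]
Then $e^{2\sigma}\varphi_\sigma=2\kappa\psi^2(e^{-2\sigma}+\eps)^{-2}$, and so
\begin{equation}\label{WeightEqn}
|D\varphi|^2\le2\kappa\big(\psi^2+|\nabla\psi|^2\big)e^{2\sigma}\varphi_\sigma .
\end{equation}

Pair the expression on the left of \eqref{DiffEqn} with $\Psi v$, take the real part, and integrate by parts. There is no contribution from infinity, because $\Psi$ and $D\Psi$ are bounded and \eqref{ExtEqn} holds. The drift term contributes
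\[
\tfrac14\int\partial_\sigma(e^{2\sigma}\Psi)|v|^2\ge\tfrac12\int\Psi e^{2\sigma}(1+\varphi_\sigma)|v|^2 .
\]
Using \eqref{SignEqn}, we get
\[
c\int\Psi|Dv|^2+\tfrac12\int\Psi e^{2\sigma}(1+\varphi_\sigma)|v|^2\le C\int\Big(\Psi|v|^2+(\Psi+|D\Psi|)|v||Dv|\Big).
\]
Hence, by Young's inequality,
\[
\int\Psi e^{2\sigma}(1+\varphi_\sigma)|v|^2\le C_1\int\Psi\big(1+|D\varphi|^2\big)|v|^2+C_1\int e^{2\varphi}|D\eta|^2|v|^2,
\]
where $C_1$ is independent of $\kappa$, $\eps$ and $\sigma_2$. By \eqref{WeightEqn}, if $\kappa$ is small and $\sigma_2$ is large, the first term on the right is at most half of the left side. Where $D\eta\ne0$, either $\psi=0$ or $\sigma\le\sigma_2$. So the second term is bounded independently of $\eps$. The lemma follows on letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{UniqueThm}]
Let $\phi$ be a smooth real section of $E$ with compact support in $V'$. By \eqref{ExtEqn}, the function
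\[
f(s)=\int_0^\infty\!\!\int_{V'}\la v(s+y,\theta),\phi(\theta)\ra\,d\theta\,dy
\]
is holomorphic and bounded on the half-strip $\{\sigma\ge\sigma_2,\ |\alpha|\le\alpha_1\}$. By Lemma \ref{DecayLem} and the Cauchy--Schwarz inequality,
\begin{equation}\label{EdgeEqn}
|f(\sigma\pm i\alpha_1)|\le C\exp(-\kappa e^{2\sigma}).
\end{equation}

Put $\lambda_0=\pi/(2\alpha_1)$, so that $\lambda_0<2$. Given $a>0$, let $\lambda<\lambda_0$ be so close to $\lambda_0$ that $a\cos(\lambda\alpha_1)\le\kappa$. By \eqref{EdgeEqn}, the modulus of $f(s)\exp(ae^{\lambda s})$ is at most $C$ on the horizontal edges of the half-strip. On the vertical edge it is at most $C\exp(ae^{\lambda\sigma_2})$. Here $C$ is independent of $a$ and $\lambda$. Inside, it is $O(\exp(ae^{\lambda\sigma}))$ with $\lambda<\lambda_0$, so the Phragm\'en--Lindel\"of principle for a half-strip of width $2\alpha_1$ applies. It gives
\[
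|f(\sigma)|\le C\exp\big(a(e^{\lambda\sigma_2}-e^{\lambda\sigma})\big)\qquad\text{for real }\sigma>\sigma_2 .
\]
Letting $\lambda\to\lambda_0$ and then $a\to\infty$, we obtain $f(\sigma)=0$. Differentiating in $\sigma$ and varying $\phi$, we conclude that $u=\tilde u$ on $(\sigma_2,\infty)\times V'$.

Every compact subset of $\Gamma$ lies in a connected precompact open set containing $p$. Both assertions of the theorem therefore follow from Lemma \ref{ContLem}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ConeCor}]
Since $S$ is closed, there are $p\in\Cone\cap S^{N-1}$ and $\rho>\pi/4$ such that the closed spherical ball of radius $\rho$ about $p$ misses $S$. This ball meets $\Cone$ in a compact subset of the manifold $(\Cone\setminus S)\cap S^{N-1}$. Let $\Gamma$ be the component of that manifold which contains $p$. Intrinsic distance is at least spherical distance, so $\delta(p)\ge\rho$. A self-shrinker asymptotic to $\Cone$ away from $S$ contains a sheet over $\Gamma$, and Theorem \ref{UniqueThm} applies.
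\end{proof}

\begin{proof}[Proof of Corollary \ref{RigidCor}]
In (a), $u=0$ is a sheet, and by Theorem \ref{UniqueThm} it is the only one. Thus $X^\perp$ vanishes on an open subset of $\Sigma$, and by analyticity it vanishes everywhere. Being closed in $\R^N$, $\Sigma$ is then invariant under dilations and contains the origin. It is smooth there, so it is a plane.

In (b), $\Sigma\times\R$ is asymptotic to $\Cone_0\times\R^{k+1}$ away from $S_0\times\R^{k+1}$. This pair is wide and invariant under $O(k+1)$. By Corollary \ref{ConeCor}, $\Sigma\times\R$ is also invariant under $O(k+1)$. As it is invariant under translation in one direction of $\R^{k+1}$, it is invariant under all translations of $\R^{k+1}$.
\end{proof}

\section{Proof of Theorem \ref{SharpThm}}

In this section $n=2$, and $\Gamma=(-\ell,\ell)$ is parametrized by arclength, with $\ell\le\pi/4$. Thus $\delta(\theta)=\ell-|\theta|$. A parallel orthonormal frame identifies the fibers of $E$ with $\R^{N-2}$. Let $u$ be a sheet over $\Gamma$, and let $\mathbf a\in\R^{N-2}$. We look for a second solution $u+v$ of \eqref{MainEqn} with
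\begin{equation}\label{DataEqn}
v(s,0)=g(s):=\exp(-se^{2s})\,\mathbf a,\qquad v_\theta(s,0)=0 .
\end{equation}

Fix $0<b<\ell$ and $0<\eps<1$. For large $\sigma_1$, put $\Lambda=e^{2\sigma_1}$ and
\[
d(s,\theta)=b-|\sigma-\sigma_1|-|\alpha|-(1+\eps)|\theta|,\qquad\mathcal D=\{d>0\}\subset\Cx\times\Gamma .
\]
Constants may now depend on $b$, $\eps$ and $\mathbf a$, but not on $\sigma_1$. Proposition \ref{ExtProp}, applied at finitely many points of $[-b,b]$, shows that $u$ is a holomorphic solution of \eqref{MainEqn} on $\mathcal D$, with $|D^ju|\le C\Lambda^{-1}$ for $j\le3$. Also, $\Re(se^{2s})=e^{2\sigma}(\sigma\cos2\alpha-\alpha\sin2\alpha)$ and $b<\pi/4$. Hence
\begin{equation}\label{TinyEqn}
|g|+|g'|+|g''|\le\omega:=e^{-c\Lambda\log\Lambda}\qquad\text{for }|\sigma-\sigma_1|+|\alpha|\le b .
\end{equation}

\begin{lem}\label{CKLem}
If $\sigma_1$ is sufficiently large, there is a holomorphic $v$ on $\mathcal D$, real for real $s$, such that $u+v$ solves \eqref{MainEqn} and \eqref{DataEqn} holds. For all $j,k\ge0$ and $d_0>0$, we have $|v|+|Dv|=O(\Lambda^{-k})$ on $\mathcal D$, and $|D^jv|=O(\Lambda^{-k})$ at the real points where $d\ge d_0$.
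\end{lem}

\begin{proof}
Write $Y=(u,u_s,u_\theta)$. After division by $G^{11}$, equation \eqref{MainEqn} takes the form
\[
u_{\theta\theta}+u_{ss}=F_0(s,\theta,Y)+F_1(\theta,Y)Y_s .
\]
Here $F_0$ and $F_1$ are holomorphic in $s$ and in small $Y$, with $|\partial_YF_0|\le C\Lambda$, $|\partial_YF_1|\le C$ and $F_1(\theta,0)=0$. With $y=(v,v_s,v_\theta)$, the equation for $v$ is therefore
\begin{equation}\label{CKEqn}
v_{\theta\theta}+v_{ss}=\mathcal N[y],
\end{equation}
where $\mathcal N[y]$ is the difference of the right sides for $Y+y$ and $Y$. We have $\mathcal N[0]=0$, and if $|y|,|\hat y|\le\Lambda^{-1}$, then
\begin{equation}\label{LipEqn}
|\mathcal N[y]-\mathcal N[\hat y]|\le C(\Lambda+|y_s|)|y-\hat y|+C\Lambda^{-1}|y_s-\hat y_s| .
\end{equation}

Let $M\ge1$ be a constant to be chosen; the constants $C$ below do not depend on it. Consider the real Banach space of continuous $f:\mathcal D\to\Cx^{N-2}$ which are holomorphic in $s$ and real for real $s$, and for which
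\[
\|f\|=\sup_{\mathcal D}\,d^{1/2}e^{-M\Lambda|\theta|}|f|<\infty .
\]
D'Alembert's formula solves $v_{\theta\theta}+v_{ss}=f$ with the data \eqref{DataEqn}:
\[
v=\tfrac12\big(g(s+i\theta)+g(s-i\theta)\big)+I,\qquad I=\frac12\int_0^\theta\!\!\int_{\theta'-\theta}^{\theta-\theta'}f(s+i\beta,\theta')\,d\beta\,d\theta' .
\]
This $v$ is real for real $s$. Let $y_f=(v,v_s,v_\theta)$ and $z_f=(I,I_s,I_\theta)$. Note that
\[
I_\theta\pm iI_s=\int_0^\theta f\big(s\pm i(\theta-\theta'),\theta'\big)\,d\theta',
\]
and that in these integrals $f$ is evaluated at points where $d\ge d(s,\theta)+\eps|\theta-\theta'|$. It follows that
\begin{equation}\label{ZEqn1}
\begin{split}
|z_f|&\le C\|f\|e^{M\Lambda|\theta|}\int_0^1e^{-M\Lambda x}(d+\eps x)^{-1/2}\,dx\\
&\le C\|f\|e^{M\Lambda|\theta|}\min\big\{1,(M\Lambda)^{-1}d^{-1/2}\big\}.
\end{split}
\end{equation}
Cauchy's inequality on a disk of radius $d/4$ gives $|f_s|\le C\|f\|e^{M\Lambda|\theta|}d^{-3/2}$. So, in the same way,
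\begin{equation}\label{ZEqn2}
|\partial_sz_f|\le C\|f\|e^{M\Lambda|\theta|}\int_0^1(d+\eps x)^{-3/2}\,dx\le C\|f\|e^{M\Lambda|\theta|}d^{-1/2}.
\end{equation}

We work in the ball $\|f\|\le r:=\Lambda^{-2}e^{-M\Lambda}$. For fixed $M$, \eqref{TinyEqn} shows that $\Lambda\omega/r\to0$ as $\Lambda\to\infty$. Thus, for large $\Lambda$ and $f$ in this ball,
\[
|y_f|\le C\Lambda^{-2}\le\Lambda^{-1},\qquad|\partial_sy_f|\le C\Lambda^{-2}d^{-1/2}.
\]
Since $y_f-y_{\hat f}=z_{f-\hat f}$, the estimates \eqref{LipEqn}, \eqref{ZEqn1} and \eqref{ZEqn2} give
\[
\|\mathcal N[y_f]-\mathcal N[y_{\hat f}]\|\le C(M^{-1}+\Lambda^{-1})\|f-\hat f\|,\qquad\|\mathcal N[y_0]\|\le C\Lambda\omega .
\]
Choose $M$ large, and then $\Lambda$ large. The map $f\mapsto\mathcal N[y_f]$ is then a contraction of the ball into itself, and its fixed point satisfies $\|f\|\le C\Lambda\omega$. The corresponding $v$ solves \eqref{CKEqn}, and $|y_f|\le C\Lambda\omega e^{M\Lambda}=O(\Lambda^{-k})$ for every $k$.

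Cauchy's inequality gives the same bound for all $s$-derivatives of $y_f$ where $d\ge d_0$. Equation \eqref{CKEqn} expresses $v_{\theta\theta}$ in terms of $y_f$ and $\partial_sy_f$. Differentiating it repeatedly shows that $v$ is smooth, and yields the stated bounds for the remaining derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SharpThm}]
Fix $\mathbf a$, and consider the solutions given by Lemma \ref{CKLem} for all $b$ and $\eps$ and all sufficiently large $\sigma_1$. Their real domains are convex and symmetric about $\theta=0$. If two of these domains meet, their intersection is therefore connected and meets the line $\theta=0$. On that line the two solutions agree to infinite order, by \eqref{DataEqn} and \eqref{CKEqn}. By Lemma \ref{ContLem} they agree on the whole intersection.

Since $b/(1+\eps)$ can be taken arbitrarily close to $\ell$, the union of the real domains is a neighborhood of infinity. By the bounds in Lemma \ref{CKLem}, the sections $u+v$ define a shrinking sheet on it. By \eqref{DataEqn}, different vectors $\mathbf a$ give different sheets. This proves (a).

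For (b), apply (a) to the sheet $u=0$ over a great circle arc of length $\pi/2$ in $S^2$, with $\mathbf a\ne0$. We obtain a nonplanar self-shrinking graph over an open subset of the quadrant $\{|x_2|<x_1\}$. In each smaller closed sector, its height function and all derivatives decay faster than any power of $|x|$. The product of this graph with $\R^{n-2}$, regarded as a submanifold of $\R^N$, is a nonplanar shrinking sheet over $\Gamma=\{x\in S^{n-1}:|x_2|<x_1\}$. The largest distance to the edge of this $\Gamma$ is $\pi/4$, attained at $(1,0,\dots,0)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964), 35--92.

\bibitem{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

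\bibitem{Ar} D. G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{BC} E. Balslev and J. M. Combes, \emph{Spectral properties of many-body Schr\"odinger operators with dilatation-analytic interactions}, Comm. Math. Phys. 22 (1971), 280--294.

\bibitem{B} J. Bernstein, \emph{Asymptotic structure of almost eigenfunctions of drift Laplacians on conical ends}, arXiv:1708.07085.

\bibitem{DH} J. M. Daniels-Holgate and O. Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, arXiv:2507.16805.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{Backward uniqueness for parabolic equations}, Arch. Ration. Mech. Anal. 169 (2003), 147--157.

\bibitem{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

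\bibitem{K} I. Khan, \emph{Uniqueness of asymptotically conical higher codimension self-shrinkers and self-expanders}, arXiv:2005.07611.

\bibitem{Le} H. Lewy, \emph{Neuer Beweis des analytischen Charakters der L\"osungen elliptischer Differentialgleichungen}, Math. Ann. 101 (1929), 609--619.

\bibitem{LS} L. Li and V. \v Sver\'ak, \emph{Backward uniqueness for the heat equation in cones}, Comm. Partial Differential Equations 37 (2012), 1414--1429.

\bibitem{Liu} Y. Liu, \emph{Uniqueness of self-shrinking ends asymptotic to a cylindrical cone}, arXiv:2611.02303.

\bibitem{M} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem{R} A. R\"uland, \emph{On the backward uniqueness property for the heat equation in two-dimensional conical domains}, Manuscripta Math. 147 (2015), 415--436.

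\bibitem{S} B. Simon, \emph{Absence of positive eigenvalues in a class of multiparticle quantum systems}, Math. Ann. 207 (1974), 133--138.

\bibitem{Wa} W. Walter, \emph{An elementary proof of the Cauchy--Kowalevsky theorem}, Amer. Math. Monthly 92 (1985), 115--126.

\bibitem{W} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014), 613--638.

\bibitem{WW} J. Wu and W. Wang, \emph{On backward uniqueness for the heat operator in cones}, J. Differential Equations 258 (2015), 224--241.

\end{thebibliography}

\end{document}
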